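\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Reg}{{\mathsf{Reg}}}
\newcommand{\Sing}{{\mathsf{Sing}}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{keylemma}[theorem]{Key Lemma}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $\mu$ be a Radon measure in $\R^{n+1}$ with growth of order $n$ and let $B$ be a ball with $\mu(B)\approx r(B)^n$. We prove that if the $n$-dimensional Riesz transform of $\mu$ has small mean oscillation in $B$, then all but a small fraction of $\mu|_B$ lies on a uniformly $n$-rectifiable set. This removes both the flatness and the $L^2$ boundedness assumptions from a theorem of Girela-Sarri\'on and Tolsa, and strengthens its conclusion. Under their flatness assumption we extend the theorem to every codimension, with a single Lipschitz graph of small slope. We also show that every reflectionless measure with growth of order $n$ in $\R^{n+1}$ is flat, which answers a question of Jaye and Nazarov and of Tolsa in codimension one.
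\end{abstract}

\title[The Riesz transform and rectifiability without flatness]{The Riesz transform and quantitative rectifiability without flatness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Girela-Sarri\'on and Tolsa \cite{GT} found a criterion, in terms of the codimension one Riesz transform, for a general Radon measure to charge a uniformly rectifiable set. It was a main tool in the solution of the two-phase problem for harmonic measure \cite{AMT}, \cite{AMTV}. The criterion requires the measure to be close to a hyperplane, and its authors left open whether this is necessary. Here we show that it is not.

We first fix some notation. Let $1\le n<d$ be integers. A Radon measure $\mu$ in $\R^d$ has growth of order $n$, with constant $C_0$, if $\mu(B(x,r))\le C_0r^n$ for all $x$ and $r$. Its Riesz transform is formally
$$\RR\mu(x)=\int K(x-y)\,d\mu(y),\qquad K(x)=\frac{x}{|x|^{n+1}}.$$
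For a ball $B$ of radius $r(B)$ and an $n$-plane $L$, put
$$\Theta_\mu(B)=\frac{\mu(B)}{r(B)^n},\qquad P_\mu(B)=\sum_{j\ge0}2^{-j}\Theta_\mu(2^jB),\qquad
\beta^L_{\mu,1}(B)=\int_B\frac{\dist(x,L)}{r(B)^{n+1}}\,d\mu(x).$$
We say that $\RR\mu=f$ in $B$ modulo constants if both sides have the same pairing with each Lipschitz function that has compact support in $B$ and $\mu$-mean zero. The pairing, recalled in Section \ref{secriesz}, does not require principal values.

\begin{theorem}\label{teo1}
Given $n\ge1$, $C_0>0$ and $0<\eta<1$, there is $\ve>0$ with the following property. Suppose that a Radon measure $\mu$ and a ball $B$ in $\R^{n+1}$ satisfy:
\begin{itemize}
\item[(a)] $P_\mu(B)\le C_0$, and $\mu(B(x,r))\le C_0r^n$ whenever $x\in B$ and $0<r\le r(B)$.
\item[(b)] $\RR\mu=f$ in $B$ modulo constants, where $\int_B|f|^2\,d\mu\le\ve\,r(B)^n$.
\end{itemize}
Then there is a uniformly $n$-rectifiable set $\Gamma$ with
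\begin{equation}\label{eqmain}
\mu(B\setminus\Gamma)\le\eta\,r(B)^n.
\end{equation}
Moreover, there are rotated Lipschitz graphs $\Gamma_1,\dots,\Gamma_J$ of slope at most $\eta$ with
\begin{equation}\label{eqint}
\mu\bigl((1-\eta)B\setminus(\Gamma_1\cup\dots\cup\Gamma_J)\bigr)\le\eta\,r(B)^n.
\end{equation}
The number $J$ and the uniform rectifiability constants depend only on $n$, $C_0$ and $\eta$.
\end{theorem}

Let us compare this with earlier work. Theorem 1.1 of \cite{GT} assumes (a), the bound $\mu(B)\approx r(B)^n$, and (b) with $f$ equal to $\RR\mu$ minus its mean on $B$. It also assumes that $\RR_{\mu|_B}$ is bounded in $L^2(\mu|_B)$ and that $\beta^L_{\mu,1}(B)$ is small for some hyperplane $L$ through the center of $B$. The conclusion is that $\mu(B\cap\Gamma)\ge\tau\mu(B)$ for some small $\tau>0$. The best later result that we know is due to Tolsa \cite[Theorem 1.5]{T-new}. It keeps the $L^2$ boundedness and the small $\tau$, and replaces flatness by the existence of a much smaller ball $B_1$ with $\Theta_\mu(B_1)\gtrsim\Theta_\mu(B)$. By Theorem \ref{teo1}, no substitute for flatness is needed, the operator bound can be dropped, and any $\tau<1$ is allowed.

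If we keep the flatness assumption, one graph suffices and the codimension is irrelevant.

\begin{theorem}\label{teo2}
Given $1\le n<d$, $C_0>0$ and $0<\eta<1$, there are $\delta,\ve>0$ with the following property. Suppose that $\mu$ and $B$ satisfy (a) and (b) in $\R^d$, and that $\beta^L_{\mu,1}(B)\le\delta$ for an $n$-plane $L$ through the center of $B$. Then there is a Lipschitz graph $\Gamma$ over $L$, of slope at most $\eta$, with $\mu(B\setminus\Gamma)\le\eta\,r(B)^n$.
\end{theorem}

The theorem of \cite{GT} was proposed as an analogue for Riesz transforms of the David--L\'eger theorem on Menger curvature \cite{Le}. Theorem \ref{teo2} has the full conclusion of the latter, in all dimensions. For AD-regular measures, the $L^2$ boundedness of the Riesz transform implies uniform rectifiability by \cite{NTV} if $d=n+1$, and by the recent preprint \cite{OAI} if $2\le n\le d-2$. Our measures satisfy no lower density bound, and we use neither of these theorems. We do not know whether flatness can be removed from Theorem \ref{teo2} when $2\le n\le d-2$, with a conclusion like \eqref{eqmain}.

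The proof of Theorem \ref{teo1} goes through a description of the case $\ve=0$. A measure with growth of order $n$ is \emph{reflectionless} if $\RR\mu=0$ modulo constants in every ball.

\begin{theorem}\label{teo3}
Every reflectionless measure with growth of order $n$ in $\R^{n+1}$ equals $c\,\HH^n|_L$ for some hyperplane $L$ and some $c\ge0$.
\end{theorem}

Jaye and Nazarov \cite{JN2} asked whether AD-regular reflectionless measures are flat, and Tolsa \cite[Question 4.10]{T-icm} asked the same under the growth condition alone. The case $n=1$ was known. For $n\ge2$ the question was open in codimension one even for AD-regular measures. Partial results appear in \cite[Corollary 1.4]{T-new} and \cite{CLL}.

\section{Preliminaries}

\subsection{Notation}
Balls are open, $B_r=B(0,r)$, and $\Theta_\mu(x,r)=\Theta_\mu(B(x,r))$. The constants $C$ and those implicit in $\lesssim$ may depend on the dimensions and on the growth constant. Other dependences are shown by subscripts or stated. We write $x=(x',x^\perp)\in\R^n\times\R^{d-n}$. The slope of a graph is the Lipschitz constant of the map that defines it. The space of Lipschitz functions with compact support in $U$ is $\Lip_c(U)$.

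A closed set $\Gamma$ is uniformly $n$-rectifiable if, for $x\in\Gamma$ and $0<r\le\operatorname{diam}\Gamma$, the set $\Gamma\cap B(x,r)$ has $\HH^n$ measure at most $Cr^n$ and has a subset of measure at least $C^{-1}r^n$ that lies in a $C$-Lipschitz image of an $n$-dimensional ball of radius $r$.

\subsection{Riesz transforms}\label{secriesz}
If $\nu$ has growth of order $n$, a splitting into annuli gives
\begin{equation}\label{eqgrowth}
\int_S\frac{d\nu(y)}{|x-y|^{n-1}}\lesssim\nu(S)^{1/n},\qquad \int_{|x-y|\ge r}\frac{d\nu(y)}{|x-y|^{n+1}}\lesssim\frac1r.
\end{equation}
If $\nu$ also has compact support, we set
$$\EE_\nu(g,\psi)=\frac12\iint\frac{(g(x)-g(y))(\psi(x)-\psi(y))}{|x-y|^{n+1}}\,d\nu(x)\,d\nu(y),\qquad\EE_\nu(g)=\EE_\nu(g,g),$$
with a scalar product when both functions are vector valued. The integral converges absolutely for Lipschitz $g$ and $\psi$. By antisymmetry, $\EE_\nu(\id,\psi)$ is the limit of the integrals of the truncations of $\RR\nu$ against $\psi\,d\nu$. The pairs with $|x-y|<t$ contribute $O(t)$ to it. Hence $\EE_\nu(\id,\psi)$ is continuous under weak convergence of measures with a common growth constant and a common compact support.

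Let $U$ be a bounded open set such that $\mu|_U$ has growth of order $n$, and suppose that $\int(1+|y|)^{-n-1}d\mu<\infty$. For $z\in U$ and $\psi\in\Lip_c(U)$ with $\int\psi\,d\mu=0$, define
$$\langle\RR\mu,\psi\rangle=\EE_{\mu|_U}(\id,\psi)+\int\psi(x)\int_{U^c}\bigl(K(x-y)-K(z-y)\bigr)\,d\mu(y)\,d\mu(x).$$
This does not depend on $U$ or $z$. Condition (b) means that $\langle\RR\mu,\psi\rangle=\int f\psi\,d\mu$ for all such $\psi\in\Lip_c(B)$. Under the assumptions of \cite{GT} the truncations of $\RR(\mu|_B)$ converge weakly in $L^2(\mu|_B)$ to the principal value, so the oscillation condition there implies (b).

Suppose that (a) and (b) hold with $B=B_1$. A linear functional that vanishes on the functions of mean zero is a multiple of the integral. So there is $a\in\R^d$ such that the function $H(x)=\int_{B^c}(K(x-y)-K(-y))\,d\mu(y)-a$ satisfies
\begin{equation}\label{eqweak}
\EE_{\mu|_B}(\id,\vphi)+\int\vphi H\,d\mu=\int\vphi f\,d\mu\quad\text{for all }\vphi\in\Lip_c(B),\qquad|\nabla H(x)|\lesssim\frac1{1-|x|}.
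\end{equation}
If $\vphi\in\Lip_c(U)$ with $U\subset B$ open, we may replace $\mu|_B$ and $H$ in this identity by $\mu|_U$ and $H+\RR(\mu|_{B\setminus U})$. Note also that each ball contained in $B$ satisfies (a) with constant $CC_0$.

\subsection{Excess and oscillation}
For $\nu$ with compact support and growth of order $n$, let
$$E(x,r;L)^2=\int\frac{r\,\dist(y,L)^2}{(r+|x-y|)^{n+3}}\,d\nu(y),\qquad E(x,r)=\min_LE(x,r;L),$$
and let $L(x,r)$ be a minimizing $n$-plane. Clearly $E(y,s;L)\approx_M E(x,r;L)$ if $|x-y|\le Mr$ and $r/2\le s\le2r$. We measure the oscillation of $\RR\nu$ by
$$\gamma(x,r)=\sup\Bigl\{r^{-n}|\EE_\nu(\id,\psi)|:\ \psi\in\Lip_c(B(x,r)),\ \int\psi\,d\nu=0,\ \int\psi^2d\nu+r\,\EE_\nu(\psi)\le r^n\Bigr\}.$$

\begin{lemma}\label{lemplanes}
Let $\Theta_\nu(x,r)\ge\theta$, $M\ge1$, and $\beta=E(x,r;L_1)+E(x,r;L_2)$. Then the angle between $L_1$ and $L_2$ is at most $C_\theta\beta$, and $\dist(y,L_2)\le C_{\theta,M}\beta r$ for $y\in L_1\cap B(x,Mr)$.
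\end{lemma}

\begin{proof}
By Chebyshev's inequality, the points of $B(x,r)$ within $C_\theta\beta r$ of both planes have measure at least $\theta r^n/2$. The points of $B(x,r)$ within $cr$ of a given $(n-1)$-plane have measure at most $Ccr^n$. So we can choose successively $n+1$ points of the first set, each at distance $\gtrsim\theta r$ from the affine span of the preceding ones. Both planes are close to the vertices of this nondegenerate simplex, and the lemma follows.
\end{proof}

\subsection{Scheme of the proofs}
In codimension one, the measures for which $\ve=0$ are the Laplacians of certain subharmonic functions, which we call stationary. Section \ref{secstat} contains their basic properties. In Section \ref{secdecay} we show, in any codimension, that $E$ decays from one scale to the next while the density stays bounded below. A stopping time argument in the tradition of \cite{DS} and \cite{Le} then gives Theorem \ref{teo2} in Section \ref{secgraph}.

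The Key Lemma of Section \ref{seckey} says that a stationary function close to $|x_{n+1}|$ is locally, up to a constant, the modulus of a harmonic function. In Section \ref{secstruct} we combine it with the maximum principle for the gradient to classify the entire stationary functions. This gives Theorem \ref{teo3} and, by compactness, \eqref{eqint}. Finally, Section \ref{secbdry} deals with the mass near $\partial B$. Because of the compactness arguments, the constants are not explicit.

\section{Stationary functions}\label{secstat}

In this section $d=n+1$, so that $\operatorname{div}K=c_n\delta_0$ with $c_n>0$. For $u$ subharmonic in an open set $\Omega$, put $\mu_u=c_n^{-1}\Delta u$. If $U\Subset\Omega$ is open, then $H_U=\nabla u-\RR(\mu_u|_U)$ is the gradient of a harmonic function in $U$. We call $u$ \emph{stationary} if, for all such $U$, the measure $\mu_u|_U$ has growth of order $n$ and
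\begin{equation}\label{eqstat}
\EE_{\mu_u|_U}(\id,\vphi)+\int\vphi\,H_U\,d\mu_u=0\qquad\text{for all }\vphi\in\Lip_c(U).
\end{equation}
The left side does not depend on $U\supset\supp\vphi$. In the plane, the regularity of such functions was studied with complex analysis in \cite{Ro}.

The \emph{rescaling} of $u$ at $(x,r)$ is the stationary function $y\mapsto(u(x+ry)-u(x))/r$. For stationary functions, $u_j\to u$ will mean locally uniform convergence with locally uniformly bounded Lipschitz constants. A \emph{blow-up} of $u$ at $x$ is such a limit of rescalings at $(x,r_j)$ with $r_j\to0$.

\begin{lemma}\label{lemcomp}
If the $u_j$ are stationary and $u_j\to u$, then $u$ is stationary, $\mu_{u_j}\to\mu_u$ weakly, and $\nabla u_j\to\nabla u$ in $L^1_{loc}$.
\end{lemma}

\begin{proof}
The Lipschitz bounds give uniform local growth bounds, and the weak convergence is clear. Let $U\Subset\Omega$ with $\mu_u(\partial U)=0$. Then $\RR(\mu_{u_j}|_U)\to\RR(\mu_u|_U)$ in $L^1_{loc}$. So the harmonic fields $H_U$ of the $u_j$ converge in distributions, hence locally uniformly in $U$, to that of $u$. Now pass to the limit in \eqref{eqstat}.
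\end{proof}

Let $V_r(x)$ be the mean of $\nabla u$ on $B(x,r)$. The mean of $K(\cdot-y)$ on this ball is $(x-y)/\max(r,|x-y|)^{n+1}$, and therefore
\begin{equation}\label{eqmean}
\partial_rV_r(x)=\frac{n+1}{r^{n+2}}\int_{B(x,r)}(y-x)\,d\mu_u(y).
\end{equation}
The next two lemmas are versions of the Cotlar inequality and the Collapse Lemma of Jaye and Nazarov \cite{JN1}.

\begin{lemma}\label{lemlip}
Stationary functions are locally Lipschitz. Every reflectionless measure $\mu$ in $\R^{n+1}$ equals $\mu_u$ for some globally Lipschitz stationary function $u$.
\end{lemma}

\begin{proof}
Let $x$ range in a compact subset of $\Omega$, and consider the radii $r=4^{-k}r_0$, $k\ge0$, with $r_0$ small and fixed. Write $\mu=\mu_u$. Call $r$ doubling if $0<\mu(B(x,4r))\le4^{n+1}\mu(B(x,r))$. For such $r$ let $U=B(x,4r)$. By the growth condition, $H_U=V_r(x)+O(1)$ in $B(x,2r)$. Test \eqref{eqstat} with a cutoff that equals $1$ on $B(x,r)$ and is supported in $B(x,2r)$. The first term is $O(\mu(U))$ by \eqref{eqgrowth}, so $|V_r(x)|\lesssim1$.

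If $r$ is not doubling, then $\Theta_\mu(x,r)\le\Theta_\mu(x,4r)/4$. Also $|V_r(x)-V_{4r}(x)|\lesssim\Theta_\mu(x,4r)$ by \eqref{eqmean}. So $V_r(x)$ changes by $O(1)$ along any run of nondoubling radii. Hence $V_r(x)$ is bounded uniformly in $r$ and $x$, which proves the first assertion.

If $\mu\ne0$ is reflectionless, define $u$ by $\nabla u(x)=\int(K(x-y)-K(-y)\chi_{|y|\ge1})\,d\mu(y)-a$. As in \eqref{eqweak}, $u$ is stationary for a suitable $a$. The preceding estimates now hold for all $x$ and $r$, with constants that depend only on the growth constant. The growth condition also forces arbitrarily large doubling radii at each $x$. So $\nabla u$ is bounded.
\end{proof}

\begin{lemma}\label{lemcollapse}
Let $u_j\to u$ be stationary. If $u$ is harmonic near $x$ and $\nabla u(x)\ne0$, then for large $j$ the measure $\mu_{u_j}$ vanishes in a fixed neighborhood of $x$.
\end{lemma}

\begin{proof}
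After a change of scale we may assume that $x=0$, and that $u$ is harmonic in $B_2$ with $\partial_eu\ge3c>0$ there, for a unit vector $e$. Take $j$ large and let $\mu=\mu_{u_j}$. Then $\tau=\mu(B_1)$ is as small as we wish, and the field $H_{B_1}$ of $u_j$ satisfies $e\cdot H_{B_1}\ge2c$ in $\overline{B}_{7/8}$.

Let $r_i=\frac12+2^{-i-1}$, $U_i=B_{r_i}$ and $m_i=\mu(U_i)$. We claim that $m_i\le4^{-ni}\tau$ for all $i\ge0$. Assume this up to the index $i$. Let $\vphi\ge0$ equal $1$ on $U_{i+1}$, vanish for $|y|\ge(r_i+r_{i+1})/2$, and have Lipschitz constant $C2^i$. On $\supp\vphi$,
$$|H_{U_i}-H_{U_0}|=|\RR(\mu|_{U_0\setminus U_i})|\lesssim\sum_{l<i}2^{nl}m_l\lesssim\tau,$$
so $e\cdot H_{U_i}\ge c$ there. By \eqref{eqstat} and \eqref{eqgrowth}, $c\,m_{i+1}\lesssim2^im_i^{1+1/n}\le\tau^{1/n}4^{-ni}\tau$. For small $\tau$ this proves the claim, and so $\mu(B_{1/2})=0$.
\end{proof}

\begin{lemma}\label{lemflat}
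Let $u$ be Lipschitz and stationary in $\R^{n+1}$, with $\mu_u$ supported in $\{x_{n+1}=0\}$. Then either $u$ is affine or $u=\alpha|x_{n+1}|+c$ with $\alpha>0$. Consequently, for any $d>n$, a reflectionless measure in $\R^d$ that is supported in an $n$-plane $L$ is a multiple of $\HH^n|_L$.
\end{lemma}

\begin{proof}
Suppose first that the horizontal gradient $\nabla'u$ is constant. Then $u=q\cdot x+\alpha|x_{n+1}|+c$ with $\alpha\ge0$. Test \eqref{eqstat} with $U=B_1$ and $\vphi$ even. The first term vanishes and $H_U-q$ is odd, so $\alpha q=0$, as required.

In general, $u(x',t)-u(x',-t)$ is harmonic and Lipschitz, hence a multiple of $t$. So $\nabla'u$ is even in $t$. Suppose that $\mu_u\neq0$ and $M=\|\nabla'u\|_\infty>0$. Take $x_j$ in the upper half-space with $|\nabla'u(x_j)|\to M$, and let $y_j$ be a nearest point of $\supp\mu_u$ to $x_j$. Put $r_j=|x_j-y_j|$. Along a subsequence, the rescalings $u_j$ at $(y_j,r_j)$ converge to some $u_\infty$, and $(x_j-y_j)/r_j\to z$. The function $u_\infty$ is harmonic in $B(z,1)$, and $|\nabla'u_\infty|$ attains its maximum $M$ at $z$. So $\nabla'u_\infty$ is constant in that ball, then in the upper half-space, and then everywhere by evenness. By the first case, $u_\infty$ is affine and nonconstant. As $0\in\supp\mu_{u_j}$, this contradicts Lemma \ref{lemcollapse}.

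For the last assertion, regard $L$ as a hyperplane of $\R^{n+1}$ and use Lemma \ref{lemlip}.
\end{proof}

\section{The Decay Lemma}\label{secdecay}

In this section and the next one the codimension is arbitrary.

\begin{lemma}[Decay Lemma]\label{lemdecay}
Given $C_0,\theta>0$, there is $A\ge2$ such that the following holds for every compactly supported $\nu$ with growth of order $n$ and constant $C_0$. If $\Theta_\nu(x,r)\ge\theta$ and $E(x,r)\le1/A$, then
$$E(x,r/2)^2\le\tfrac34E(x,r)^2+A^{n+2}\gamma(x,Ar)^2.$$
\end{lemma}

We divide the height by the excess, bound its fractional energy, and show that the limit is affine. This scheme, a form of De Giorgi's harmonic approximation, is the one used in \cite{OAI} for AD-regular measures. Without lower density bounds there are two further difficulties. The limiting density might vanish on part of the plane, which Lemma \ref{lemflat} rules out. Also, the excess might be carried by a small mass far from the plane, which Step 3 rules out.

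\begin{proof}
Suppose that the lemma fails for $A=j$, with measures $\mu_j$, $x=0$ and $r=1$. Let $e_j=E(0,1)\le1/j$. Since $E(0,1/2)\lesssim e_j$, we have $e_j>0$ and $j^{n+2}\gamma(0,j)^2\lesssim e_j^2$. After rotations, and along a subsequence, the minimizing planes are $\R^n\times\{b_j\}$ with $b_j\to b$. Put
$$h_j(y)=y^\perp-b_j,\qquad v_j=h_j/e_j,\qquad w(y)=(1+|y|)^{-n-3},\qquad\|\psi\|_j^2=\int|\psi|^2d\mu_j+\EE_{\mu_j}(\psi).$$
Then $\int|v_j|^2w\,d\mu_j=1$, and for $\psi\in\Lip_c(B_j)$ with $\int\psi\,d\mu_j=0$,
\begin{equation}\label{eqalmost}
|\EE_{\mu_j}(\id,\psi)|+|\EE_{\mu_j}(v_j,\psi)|\lesssim j^{-1/2}\|\psi\|_j.
\end{equation}
By Cauchy--Schwarz and \eqref{eqgrowth}, for $R\ge1$,
\begin{equation}\label{eqtail}
\int_{|y|\ge R}|v_j(y)|\,|y|^{-n-2}\,d\mu_j(y)\lesssim R^{-1/2}.
\end{equation}
Fix $\vphi_0\in\Lip_c(B_2)$, nonnegative and equal to $1$ on $B_1$, so that $\int\vphi_0\,d\mu_j\ge\theta$. Constants in this proof may depend on $\theta$.

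\smallskip\noindent\emph{Step 1. The limit measure.}
We may assume that $\mu_j\to\mu$ weakly. Then $\mu\ne0$ is supported in $L=\R^n\times\{b\}$. If $\psi\in\Lip_c(\R^d)$ has $\mu$-mean zero, then $\psi_j=\psi-t_j\vphi_0$ has $\mu_j$-mean zero for some $t_j\to0$. The part of $\mu_j$ outside $B_R$ contributes $O(1/R)$ to $\EE_{\mu_j}(\id,\psi_j)$, so \eqref{eqalmost} gives $\langle\RR\mu,\psi\rangle=0$. By Lemma \ref{lemflat}, $\mu=c\,\HH^n|_L$ with $c>0$.

\smallskip\noindent\emph{Step 2. The energy bound.}
Fix $R\ge6$ and let $\nu_j=\mu_j|_{B_{2R}}$. In Steps 2 and 3 constants may depend on $R$. For $\psi\in\Lip_c(B_R)$ set
$$D_j(\psi)=\EE_{\nu_j}(v_j,\psi)+\int q_jv_j\psi\,d\mu_j,\qquad q_j(x)=\int_{|y|\ge2R}\frac{d\mu_j(y)}{|x-y|^{n+1}}\lesssim1.$$
If $\psi$ has mean zero, then $|D_j(\psi)-\EE_{\mu_j}(v_j,\psi)|\lesssim\|\psi\|_{L^1(\mu_j)}$ by \eqref{eqtail}. For general $\psi$ we subtract a multiple of $\vphi_0$ and obtain from \eqref{eqalmost}
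\begin{equation}\label{eqD}
|D_j(\psi)|\lesssim j^{-1/2}\|\psi\|_j+\bigl(1+|D_j(\vphi_0)|\bigr)\|\psi\|_{L^1(\mu_j)}.
\end{equation}
Summing over components, this also holds for $\R^{d-n}$-valued $\psi$.

Let $\vphi\in\Lip_c(B_R)$ satisfy $0\le\vphi\le1$ and $\vphi=1$ on $B_{R/2}$, and put $X_j=\EE_{\nu_j}(\vphi v_j)^{1/2}<\infty$. The supports of $\vphi_0$ and $1-\vphi$ are separated, so $|D_j(\vphi_0)|\lesssim1+X_j$. By \eqref{eqgrowth}, $\|\vphi^2v_j\|_j\lesssim1+X_j$ and
$$X_j^2-\EE_{\nu_j}(v_j,\vphi^2v_j)=\frac12\iint v_j(x)\cdot v_j(y)\,\frac{(\vphi(x)-\vphi(y))^2}{|x-y|^{n+1}}\,d\nu_j\,d\nu_j\lesssim1.$$
So \eqref{eqD} with $\psi=\vphi^2v_j$ gives $X_j^2\lesssim1+X_j$. Thus $X_j$ and $D_j(\vphi_0)$ are bounded. Since $R$ is arbitrary,
\begin{equation}\label{eqenergy}
\limsup_j\iint_{B_R\times B_R}\frac{|v_j(x)-v_j(y)|^2}{|x-y|^{n+1}}\,d\mu_j\,d\mu_j<\infty\qquad\text{for all }R.
\end{equation}

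\smallskip\noindent\emph{Step 3. The mass far from the plane.}
We claim that for all $R,s>0$,
\begin{equation}\label{eqdust}
\mu_j\bigl(B_{R/2}\cap\{|h_j|>2s\}\bigr)=o(e_j^2).
\end{equation}
Here constants may also depend on $s$. The set $S=B_{2R}\cap\{|h_j|>s\}$ satisfies $\mu_j(S)\lesssim e_j^2$. Take $\psi=\vphi\,\chi(|h_j|)\,h_j/|h_j|$, where $\chi\ge0$ is Lipschitz, vanishes on $[0,s]$ and equals $1$ on $[2s,\infty)$. This function has bounded Lipschitz norm and vanishes off $S$. So $\|\psi\|_j\lesssim e_j$ and $\|\psi\|_{L^1(\mu_j)}\lesssim e_j^2$. As $v_j\cdot\psi\ge0$, \eqref{eqD} gives $\EE_{\nu_j}(h_j,\psi)\le o(e_j^2)$.

The pairs in $S\times S$ contribute $O(\mu_j(S)^{1+1/n})=o(e_j^2)$ to $\EE_{\nu_j}(h_j,\psi)$, by \eqref{eqgrowth}. For $x\in S$ and $y\in B_{2R}\setminus S$ the numerator is
$$\psi(x)\cdot(h_j(x)-h_j(y))\ge|\psi(x)|\,(|h_j(x)|-s)\ge0,$$
and it is at least $s$ if $x$ belongs to the set in \eqref{eqdust}. Since $\mu_j(B_{2R}\setminus S)\ge\theta/2$ for large $j$, the claim follows.

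\smallskip\noindent\emph{Step 4. The limit height is affine.}
Identify $L$ with $\R^n$. By the $L^2$ bound we may assume that $v_j\mu_j\to v\mu$ weakly, with $\int|v|^2w\,d\mu\le1$, and that $|v_j|\mu_j$ converges to a measure absolutely continuous with respect to $\mu$. Let $\psi\in C_c^\infty(\R^n)$ have integral zero. Extend it to a function in $\Lip_c(\R^d)$ and correct it to $\psi_j$ as in Step 1. Then $\EE_{\mu_j}(v_j,\psi_j)\to0$.

For large $R$, the pairs outside $B_R\times B_R$ contribute $O(R^{-1/2})$ to this integral, by \eqref{eqtail} and the zero mean. The pairs in $B_R\times B_R$ with $|x-y|\le t$ contribute $O_R(t^{1/2})$, by \eqref{eqenergy} and Cauchy--Schwarz. The rest converges to
$$\int_{B_R}v(x)\int_{y\in B_R,\,|x-y|>t}\frac{\psi(x)-\psi(y)}{|x-y|^{n+1}}\,d\mu(y)\,d\mu(x).$$
Letting $t\to0$ and then $R\to\infty$, we get $\int v\,(-\Delta)^{1/2}\psi\,dx=0$. For Schwartz functions $\psi$ with integral zero, $(1+|x|)^{n+2}|(-\Delta)^{1/2}\psi|$ is bounded by a Schwartz seminorm of $\psi$. So the identity extends to them by density. Hence the Fourier transform of $v$ is supported at the origin and $v$ is a polynomial. Since $\int|v|^2w\,d\mu<\infty$, it is affine.

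\smallskip\noindent\emph{Step 5. Conclusion.}
Let $z_j(y)=v_j(y)-v(y')$, which also satisfies \eqref{eqenergy}. Fix $R$ and $0<s<1$. For large $j$ the set $B_R\cap\{|h_j|\le2s\}$ is covered by finitely many disjoint boxes $Q=I\times\{|y^\perp-b|\le3s\}$, where $I\subset\R^n$ is a cube of side $s$. For each box, $\mu_j(Q)\to cs^n$ and $\int_Qz_j\,d\mu_j\to0$. Therefore
$$\int_Q|z_j|^2d\mu_j\le o(1)+\frac{Cs^{n+1}}{\mu_j(Q)}\iint_{Q\times Q}\frac{|z_j(x)-z_j(y)|^2}{|x-y|^{n+1}}\,d\mu_j\,d\mu_j.$$
We sum over $Q$, use \eqref{eqdust} on the rest of $B_R$, and let $j\to\infty$ and then $s\to0$. This gives $\int_{B_R}|z_j|^2d\mu_j\to0$.

The distance from $y$ to the $n$-plane $\{z_j=0\}$ is at most $e_j|z_j(y)|$. For $|y|\ge R$ the weight in $E(0,1/2)^2$ is at most $(\frac12+\frac CR)\,w(y)$, and $\int_{|y|\ge R}|v(y')|^2w\,d\mu_j=O(1/R)$. Thus
$$\limsup_j\,e_j^{-2}E(0,1/2)^2\le\bigl(\tfrac12+\tfrac CR\bigr)\bigl(1+O(R^{-1/2})\bigr)^2<\tfrac34$$
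for large $R$, a contradiction.
\end{proof}

\section{The Lipschitz graph: proof of Theorem \ref{teo2}}\label{secgraph}

We may assume that $B=B_1$ and $L=\R^n\times\{0\}$. The coefficients $E$ and $\gamma$ refer to $\nu=\mu|_B$, which has growth of order $n$. We choose small parameters in the order $t$, $\sigma$, $s$, and finally $\delta$ and $\ve$, each sufficiently small in terms of the preceding ones. Let $A$ be given by the Decay Lemma with $\theta=t$, and put $r_k=2^{-k}s$ and $L_k(x)=L(x,r_k)$. Sets are measured with outer measure where necessary.

\subsection{A square function estimate}
The form $\EE_\nu$, on the functions of $L^2(\nu)$ where it is finite, is closed and densely defined. Let $\Lambda\ge0$ be the associated self-adjoint operator and let $f_k=(1+Ar_k\Lambda)^{-1}f$, componentwise. For Lipschitz $\psi$ we then have
\begin{equation}\label{eqres}
\int f\psi\,d\nu=\int f_k\psi\,d\nu+Ar_k\,\EE_\nu(f_k,\psi).
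\end{equation}
Define measures $\lambda_k$ by
$$\lambda_k(S)=Ar_k\int_S\int\frac{|f_k(y)-f_k(z)|^2}{|y-z|^{n+1}}\,d\nu(z)\,d\nu(y).$$
Since $\sum_k Ar_k\xi/(1+Ar_k\xi)^2\lesssim1$ for $\xi\ge0$, the spectral theorem gives
\begin{equation}\label{eqsq}
\sum_k\lambda_k(\R^d)\lesssim\|f\|_{L^2(\nu)}^2\le\ve.
\end{equation}
Put $g_k(x)=r_k^{-n}\lambda_k(B(x,Ar_k))$. If $x\in(1-t)B$ and $\Theta_\nu(x,r_k)\ge t$, then
\begin{equation}\label{eqgamma}
\gamma(x,Ar_k)^2\lesssim_t g_k(x)+r_k^2.
\end{equation}
Indeed, let $\psi$ be admissible for $\gamma(x,Ar_k)$ and use \eqref{eqweak} and \eqref{eqres}. As $\psi$ has mean zero, $|\int\psi H\,d\nu|\lesssim_tr_k^{n+1}$. For the same reason we may subtract from $f_k$ its mean $m$ on $B'=B(x,Ar_k)$, and
$$\int_{B'}|f_k-m|^2d\nu\le\frac1{\nu(B')}\iint_{B'\times B'}|f_k(y)-f_k(z)|^2\,d\nu\,d\nu\lesssim_t\lambda_k(B').$$
So by Cauchy--Schwarz both terms on the right of \eqref{eqres} are at most $C_tr_k^ng_k(x)^{1/2}$.

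\subsection{The stopping conditions}
Let $G$ be the set of $x\in(1-t)B$ with $g_k(x)\le\sigma^2$ for all $k$. By \eqref{eqsq}, $\sum_k\int g_k\,d\nu\lesssim_t\ve$. The part of $B\setminus(1-t)B$ within distance $t$ of $L$ is covered by $Ct^{1-n}$ balls of radius $t$, and the rest has measure at most $\delta/t$. Hence $\nu(B\setminus G)\lesssim t$.

Let $S_k$ be the set of $x\in G$ such that, for all $0\le i\le k$:
\begin{itemize}
\item[(i)] $\Theta_\nu(x,r_i)\ge t$;
\item[(ii)] $L_i(x)$ is a graph over $L$ of slope at most $t$;
\item[(iii)] $\dist(x,L_i(x))\le t\,r_i$.
\end{itemize}
For all $x$ we have $E(x,s;L)^2\le\delta s^{-n-2}\le\sigma^2$. So if (i) holds for $i=0$, then Lemma \ref{lemplanes} gives (ii), and also (iii) provided that $|x^\perp|\le ts/2$. The points with $|x^\perp|>ts/2$ have measure at most $2\delta/(ts)$. The other points where (i) fails for $i=0$ are covered by $Cs^{-n}$ balls of measure less than $ts^n$. Thus $\nu(B\setminus S_0)\lesssim t$.

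If $x\in S_k$ and $i\le k+1$, then the Decay Lemma, \eqref{eqgamma} and induction give
\begin{equation}\label{eqrec}
E(x,r_i)^2\le(\tfrac34)^i\delta s^{-n-2}+C_t\sum_{l<i}(\tfrac34)^{i-l}\bigl(g_l(x)+r_l^2\bigr)\lesssim_t\sigma^2.
\end{equation}
It follows that
\begin{equation}\label{eqcone}
|x^\perp-y^\perp|\lesssim t\,(|x'-y'|+r_k)\qquad\text{for }x,y\in S_k.
\end{equation}
To see this, let $\rho=\max(|x-y|,r_k)$. If $\rho>s$, use that $|x^\perp|,|y^\perp|\le2ts$. Otherwise take $i\le k$ with $\rho\le r_i<2\rho$. By (iii), \eqref{eqrec} and Lemma \ref{lemplanes}, both points are within $2tr_i$ of $L_i(x)$, whose slope is at most $t$. In both cases $|x^\perp-y^\perp|\lesssim t\rho$, which gives \eqref{eqcone}.

By \eqref{eqcone} and Kirszbraun's theorem, $\bigcap_kS_k$ lies on a graph over $L$ of slope $Ct$. So it suffices to show that $Y=S_0\setminus\bigcap_kS_k$ has measure $O(t)$, and then to take $t\ll\eta$.

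\subsection{The stopped points}
For $x\in S_k\setminus S_{k+1}$ put $r(x)=r_k$. Split $Y=Y_1\cup Y_2\cup Y_3$ according to the first of (i), (ii), (iii) that fails for $i=k+1$. In any subset of $Y$ we can select points $x_m$ greedily, in order of decreasing $r(x_m)$, so that the balls $B(x_m,r(x_m)/2)$ cover the subset and each center lies outside the earlier balls. By \eqref{eqcone}, the $n$-dimensional discs $D_m$ with center $x_m'$ and radius $r(x_m)/8$ are disjoint. For $Y_1$ this gives
$$\nu(Y_1)\le t\sum_mr(x_m)^n\lesssim t.$$

Let $\TT_k$ be the family of cubes $I$ of the grid of side $r_k$ in $\R^n$ such that the closed cube $2I$ contains $x'$ for some $x\in S_k$. Choose one such point $x_I$. Let $e_I=E(x_I,r_k)$, and let $a_I$ be the affine map whose graph is $L_k(x_I)$. For $l\le k$ and any $y$, the cubes $I\in\TT_k$ with $|x_I-y|<Ar_l$ have total volume $\lesssim_tr_l^n$. So $\sum_{I\in\TT_k}g_l(x_I)\,r_k^n\lesssim_t\lambda_l(\R^d)$. By \eqref{eqrec} and \eqref{eqsq}, the numbers $\xi_k^2=\sum_{I\in\TT_k}e_I^2r_k^n$ satisfy
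\begin{equation}\label{eqcarl}
\sum_k\xi_k^2\lesssim_t\delta s^{-n-2}+\ve+s^2\lesssim\sigma^2.
\end{equation}
If $x\in Y_3$, $r(x)=r_k$ and $x'\in I\in\TT_k$, then $|x-x_I|\lesssim r_k$ by \eqref{eqcone}, and $\dist(x,L_k(x_I))\ge tr_k/4$ by Lemma \ref{lemplanes}. By Chebyshev's inequality and \eqref{eqcarl}, $\nu(Y_3)\lesssim_t\sigma^2$.

It remains to treat $Y_2$. For each grid take the usual smooth partition of unity $\{\vphi_I\}$, with $\vphi_I$ supported in the interior of $2I$. Set
$$A_k=\sum_{I\in\TT_k}\vphi_Ia_I,\qquad b_k=\sum_{I\in\TT_{k+1}}\sum_{I'\in\TT_k}\vphi_I\vphi_{I'}\,(a_I-a_{I'}).$$
Let $I\in\TT_k\cup\TT_{k+1}$ and $I'\in\TT_k$, with $2I\cap2I'\ne\varnothing$. By \eqref{eqcone} and Lemma \ref{lemplanes},
$$|a_I-a_{I'}|+r_k|\nabla a_I-\nabla a_{I'}|\lesssim_t(e_I+e_{I'})\,r_k\quad\text{on }2I.$$
Hence, for $p=0,1,2$,
$$\|\nabla^pb_k\|_\infty\lesssim_t\sigma r_k^{1-p},\qquad\|\nabla^pb_k\|_2\lesssim_t(\xi_k+\xi_{k+1})\,r_k^{1-p}.$$
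For $k\le l$ we have $|\int\nabla b_k\cdot\nabla b_l|\le\|\Delta b_k\|_2\|b_l\|_2\lesssim_t2^{k-l}(\xi_k+\xi_{k+1})(\xi_l+\xi_{l+1})$. So $F=\sum_kb_k$ satisfies $\|\nabla F\|_2^2\lesssim_t\sigma^2$.

Select points $x_m\in Y_2$ as above, and let $r(x_m)=r_k$. Near $x_m'$ we have $\sum_{l<k}b_l=A_k-A_0$. By Lemma \ref{lemplanes}, $|\nabla A_0(x_m')|\lesssim_t\sigma$, and $\nabla A_k(x_m')$ differs by $O_t(\sigma)$ from the gradient of the map defining $L_{k+1}(x_m)$, whose norm exceeds $t$. On $D_m$, the oscillation of $\nabla b_l$ is $\lesssim_t2^{l-k}\sigma$ for $l<k$, and its mean is $\lesssim_t2^{k-l}\sigma$ in norm for $l\ge k$, by the divergence theorem. So the mean of $\nabla F$ on $D_m$ has norm at least $t/2$. Therefore
$$\nu(Y_2)\lesssim\sum_mr(x_m)^n\lesssim t^{-2}\|\nabla F\|_2^2\lesssim_t\sigma^2.$$
For $\sigma$ small we get $\nu(Y)\lesssim t$, and Theorem \ref{teo2} is proved.\qed

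\section{The Key Lemma}\label{seckey}

From now on $d=n+1$. A point $x$ is \emph{regular} for a stationary function $u$ if, near $x$,
$$u=|v|+c,\qquad\text{with $v$ harmonic, $\nabla v(x)\neq0$, and $c$ constant.}$$
We allow $v(x)\ne0$, in which case $u$ is harmonic near $x$. The regular points form an open set $\Reg$, in which $\supp\mu_u$ is a smooth hypersurface. The other points are \emph{singular} and form the set $\Sing$.

\begin{keylemma}\label{keylemma}
Let $u_j\to u$ be stationary and let $x_j\to x$. If $x$ is regular for $u$, then $x_j$ is regular for $u_j$ for all large $j$.
\end{keylemma}

The Decay Lemma can be iterated only while the density stays bounded below. We show that it does so at the points where $u_j$ is touched from below by a paraboloid. The use of contact points is modeled on viscosity arguments for equations that degenerate where the gradient vanishes, as in \cite{IS}.

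\begin{proof}
If $u$ is harmonic near $x$, use Lemma \ref{lemcollapse}. Otherwise rescale $u_j$ at $(x_j,\rho_j)$, with $\rho_j\to0$ slowly, and rotate. We may then assume that $x_j=0$, that the $u_j$ are uniformly Lipschitz in $B_{2R_j}$ with $R_j\to\infty$, and that $u_j\to u=\alpha|y_{n+1}|$ with $\alpha>0$. Define $\theta$ by $\Theta_{\mu_u}(0,1)=2\theta$. Constants may depend on $\theta$ and on the Lipschitz bound.

We compute $\Theta$, $E$ and $\gamma$ for $\mu_j=\mu_{u_j}|_{B_{R_j}}$. The field $H_{B_{R_j}}$ is harmonic and its modulus has bounded mean in $B_{R_j}$, so its gradient is $O(1/R_j)$ in $B_{R_j/2}$. Thus $\gamma(x,r)\lesssim r/R_j$ for $x\in B_2$ and $r\le R_j/4$. Also $E(x,1;\{y_{n+1}=0\})\to0$ uniformly in $x\in B_2$. Put $r_i=2^{-i}$, and call $(x,k)$ \emph{good} if $\Theta(x,r_i)\ge\theta$ for $0\le i\le k$. Let $N_i$ be a suitably oriented unit normal to $L(x,r_i)$. By the Decay Lemma and Lemma \ref{lemplanes}, for good $(x,k)$ with $x\in B_2$,
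\begin{equation}\label{eqgood}
E(x,r_i)\le o(1)\,(\tfrac9{10})^i\quad(i\le k),\qquad|N_0-e_{n+1}|+\sum_{i<k}|N_{i+1}-N_i|=o(1).
\end{equation}
Here $o(1)\to0$ as $j\to\infty$, uniformly in $x$ and $k$.

Choose $\kappa_j>0$ with $\kappa_j\to0$ and $\sup_{B_5}|u_j-u|=o(\kappa_j)$. For $z\in\R^n$ with $|z|\le1$, a \emph{contact point} for $z$ is a point $x$ where $u_j(y)+\kappa_j|y'-z|^2$ attains its minimum on $\overline B_5$. Comparison with the value at $(z,0)$ shows that $|x-(z,0)|=o(1)$, uniformly in $z$. In particular $(x,0)$ is good for large $j$. We will use the following fact several times.

\begin{itemize}
\item[$(*)$] Let $x_j$ be contact points of $u_j$, with $(x_j,k_j)$ good. Then, along a subsequence, the rescalings of $u_j$ at $(x_j,r_{k_j})$ converge to $\alpha'|y_{n+1}|$ for some $\alpha'>0$, and $\dist(x_j,L(x_j,r_{k_j}))=o(r_{k_j})$.
\end{itemize}
Indeed, by \eqref{eqgood} the Laplacian of a limit is nonzero and is supported on the limit of the rescaled planes, which is a horizontal hyperplane. Since $\kappa_j\to0$, the limit function has its minimum at the origin. So $(*)$ follows from Lemma \ref{lemflat}.

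\smallskip\noindent\emph{Step 1. For large $j$, $(x,k)$ is good for all contact points $x$ and all $k$.}
Otherwise, along a subsequence, there are contact points $x=x_j$ for $z=z_j$, and $k=k_j$, such that $(x,k)$ is good and $\Theta(x,r_{k+1})<\theta$. Then $\alpha'\le\alpha/2$ in $(*)$. We get a contradiction from an integral form of Hopf's lemma. The function
$$w(y)=u_j(x+y)-u_j(x)+\kappa_j\bigl(|x'+y'-z|^2-|x'-z|^2\bigr)$$
satisfies $0\le w(y)\lesssim|y|$ in $B_1$, and $\Delta w=c_n\mu_j(x+\cdot)+2n\kappa_j$. For a unit vector $N$ let
$$h(r,N)=r^{-n-2}\int_{\partial B_r}w(y)\,|y\cdot N|\,d\HH^n(y).$$
This is Lipschitz in $N$, uniformly in $r\le1$. By Green's formula, applied to mollifications of $w$,
$$r^{n+2}\,\partial_rh(r,N)=\int_{B_r}|y\cdot N|\,d\Delta w-2\int_{B_r\cap N^\perp}w\,d\HH^n\le\int_{B_r}|y\cdot N|\,d\Delta w$$
for a.e.\ $r$. Put $d_i=\dist(x,L(x,r_i))/r_i$. Integrating over $[r_{i+1},r_i]$ with $N=N_i$, we find for $i<k$
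$$h(r_i,N_i)-h(r_{i+1},N_{i+1})\lesssim E(x,r_i)+d_i+\kappa_jr_i+|N_i-N_{i+1}|.$$
By Lemma \ref{lemplanes}, $d_i\le\frac12d_{i+1}+CE(x,r_i)$, and $d_k=o(1)$ by $(*)$. So $\sum_{i\le k}d_i=o(1)$. Summing over $i$ and using \eqref{eqgood}, we get $h(r_k,N_k)\ge h(1,N_0)-o(1)$. In the limit this says that $\alpha'\ge\alpha$, a contradiction.

\smallskip\noindent\emph{Step 2. For large $j$, each contact point $x$ for $z$ satisfies $x'=z$.}
Fix $j$ and $x$. By Step 1 and \eqref{eqgood}, $E(x,r_i)\to0$ and $N_i\to N$, where $N$ is close to $e_{n+1}$. Consider a blow-up of $u_j$ at $x$. Its Laplacian is supported on a hyperplane orthogonal to $N$, and its support contains $0$ by the density bound. By Lemma \ref{lemflat},
\begin{equation}\label{eqblow}
\text{every blow-up of $u_j$ at $x$ has the form $\alpha'|y\cdot N|$ with $\alpha'>0$.}
\end{equation}
The contact condition gives $\alpha'|y\cdot N|\ge p\cdot y$ for all $y$, where $p=-2\kappa_j(x'-z,0)$. So $p$ is parallel to $N$. As $p$ is horizontal, $p=0$.

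Let $m(z)$ be the minimum of $u_j$ on $\{y\in\overline B_5:y'=z\}$. We have shown that $m(z)\le m(\tilde z)+\kappa_j|z-\tilde z|^2$ for $|z|,|\tilde z|\le1$. Hence $m$ is a constant $c_j$ in the unit disc. In the cylinder $Z=\{|y'|<1,\,|y_{n+1}|<1\}$ we thus have $u_j\ge c_j$. The set $\Gamma_j=\{y\in Z:u_j(y)=c_j\}$ consists of contact points and projects onto the open unit disc.

\smallskip\noindent\emph{Step 3. Reflection.}
For large $j$, $\Gamma_j$ is a graph of slope at most $1$. Otherwise take $x_j,y_j\in\Gamma_j$ violating this, and apply $(*)$ with $r_{k_j}\approx|x_j-y_j|$. The limit $\alpha'|y_{n+1}|$ would vanish at a point with $y_{n+1}\ne0$. Next, $\supp\mu_j\cap Z\subset\Gamma_j$ for large $j$. Otherwise take $y_j\in\supp\mu_j\cap Z\setminus\Gamma_j$ and $x_j\in\Gamma_j$ with $x_j'=y_j'$. Then $(*)$ with $r_{k_j}\approx|x_j-y_j|$ contradicts Lemma \ref{lemcollapse}.

Define $v_j=u_j-c_j$ above $\Gamma_j$ and $v_j=c_j-u_j$ below. The positive and negative parts of $v_j$ are Lipschitz in $Z$ and harmonic where they are positive. So they are subharmonic, and their Laplacians are measures on $\Gamma_j$ with local growth of order $n$. Thus $\Delta v_j=g\,\HH^n|_{\Gamma_j}$ with $g$ locally bounded. By \eqref{eqblow}, every blow-up of $v_j$ at a point of $\Gamma_j$ is linear. Hence $g$ vanishes at its Lebesgue points, and $v_j$ is harmonic in $Z$. Since $v_j\to\alpha y_{n+1}$, we have $\nabla v_j(0)\ne0$ for large $j$. As $u_j=|v_j|+c_j$, the origin is regular.
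\end{proof}

\section{The structure of stationary functions}\label{secstruct}

If a stationary $u$ is differentiable at $x$ with $\nabla u(x)\ne0$, then $x$ is regular, by the Key Lemma applied to the blow-up. So $\nabla u=0$ a.e.\ in $\Sing$. In $\Reg$ the field $\nabla v$ is locally determined up to sign. Hence in each ball contained in $\Reg$ there is a harmonic $v$ with $\nabla u=\pm\nabla v$ a.e., and the same holds in $\R^{n+1}$ if all its points are regular. We set $g=|\nabla v|>0$ in $\Reg$ and $g=0$ in $\Sing$. Then $g=|\nabla u|$ a.e., and $g$ is smooth and subharmonic in $\Reg$.

\subsection{Entire functions and the proof of Theorem \ref{teo3}}
We call $u$ \emph{elementary} if $u=a\cdot x+c$ or $u=|a\cdot x-b|+c$, with $a\ne0$. Elementary functions have no singular points. The next proof uses the touching ball argument of \cite{Vi} and \cite{NTV}.

\begin{lemma}\label{lemaffine}
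Let $u$ be Lipschitz and stationary in $\R^{n+1}$. If $\nabla u$ equals a constant $a\neq0$ in some nonempty open set, then $u$ is elementary.
\end{lemma}

\begin{proof}
Let $D$ be the component of $\R^{n+1}\setminus\supp\mu_u$ that contains a ball in this set. Then $\nabla u=a$ in $D$, and we may assume that $D\ne\R^{n+1}$. Let $z\in D$, let $x\in\partial D$ be a nearest point to $z$, and put $N=(z-x)/|z-x|$. A blow-up $u_1$ of $u$ at $x$ equals $a\cdot y$ in $\{y\cdot N>0\}$. As $\nabla u_1$ is bounded, \eqref{eqmean} gives
$$\int_0^1r^{-n-2}\int_{B_r}|y\cdot N|\,d\mu_{u_1}(y)\,dr<\infty.$$
So a blow-up $u_2$ of $u_1$ at $0$ has its Laplacian supported in $N^\perp$. If $u_2$ were affine, then $u_2=a\cdot y$, and two applications of Lemma \ref{lemcollapse} would give $x\notin\supp\mu_u$. By Lemma \ref{lemflat}, therefore, $u_2=|a\cdot y|$ and $N=a/|a|$. Two applications of the Key Lemma show that $x$ is regular for $u$.

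Since $N$ does not depend on $z$, the function $\dist(\cdot,\partial D)$ has gradient $N$ a.e.\ in $D$. So it equals $y\cdot N-b$ there, and $D$ is the half-space $\{y\cdot N>b\}$. Near $x$ we have $u=|v|+c$, and necessarily $v=\pm a\cdot(y-x)$. Hence $\nabla u=-a$ on the other side of $\partial D$ near $x$. By the same argument, the corresponding component is the opposite half-space.
\end{proof}

\begin{lemma}\label{lemliouville}
A Lipschitz stationary function $u$ in $\R^{n+1}$ is constant or elementary.
\end{lemma}

\begin{proof}
Suppose that $M=\|\nabla u\|_\infty=\sup g>0$. If $\Sing=\varnothing$, then $\nabla u=\pm\nabla v$ with $v$ entire, and $\nabla v=a$ is constant by Liouville's theorem. So $u$ is a function of $a\cdot x$ with derivative $\pm1$. This function is convex because $u$ is subharmonic, and thus $u$ is elementary.

Suppose that $\Sing\ne\varnothing$. Take $x_j\in\Reg$ with $g(x_j)\to M$, and rescale at $(x_j,\dist(x_j,\Sing))$. A subsequence of the rescalings $u_j$ converges to some $u_\infty$. Each $u_j$ has a singular point in $\partial B_1$, and by the Key Lemma so does $u_\infty$. In $B_1$ we have $\nabla u_j=\pm\nabla v_j$, where $v_j$ is harmonic, $|\nabla v_j|\le M$ and $|\nabla v_j(0)|\to M$. By the maximum principle, a subsequence of $\nabla v_j$ converges to a constant $a$ with $|a|=M$. By Lemma \ref{lemcomp}, $\nabla u_\infty=\pm a$ a.e.\ in $B_1$. As before, $u_\infty$ agrees in $B_1$ with an elementary function. By Lemma \ref{lemaffine} it is elementary, so it has no singular points. This is a contradiction.
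\end{proof}

Theorem \ref{teo3} follows at once from Lemmas \ref{lemlip} and \ref{lemliouville}.

\subsection{The singular set}

\begin{lemma}\label{lemsing}
If $u$ is stationary in an open set $\Omega$, then $\mu_u(\Sing)=0$.
\end{lemma}

\begin{proof}
We first show that $g$ is continuous. Let $x_j\in\Reg$ converge to a point of $\Sing$, and rescale at $(x_j,\dist(x_j,\Sing))$. Any limit of the rescalings is entire and has a singular point, so it is constant by Lemma \ref{lemliouville}. With the notation of the preceding proof, $\nabla v_j\to0$ in $L^1(B_1)$, and hence $g(x_j)=|\nabla v_j(0)|\to0$.

Thus $g\ge0$ is continuous, and subharmonic where it is positive. So it is subharmonic in $\Omega$, and $g\in W^{1,2}_{loc}(\Omega)$. Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. For $t>0$ the function $\chi(g/t)$ is smooth, and
$$\operatorname{div}\bigl(\chi(g/t)\nabla u\bigr)=c_n\,\chi(g/t)\,\mu_u+t^{-1}\chi'(g/t)\,\nabla g\cdot\nabla u.$$
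The last term vanishes off $\{t\le g\le2t\}$ and is bounded by $C|\nabla g|$, so it tends to $0$ in $L^1_{loc}$ as $t\to0$. The left side tends to $\Delta u$ in distributions. Hence $\mu_u=\mu_u|_{\Reg}$.
\end{proof}

\subsection{Proof of \eqref{eqint}}
Let $B=B_1$ and suppose that the assertion fails for some $\eta$. Then there are measures $\mu_j$ that satisfy (a), and (b) with $\ve=1/j$, for which \eqref{eqint} fails for every choice of $j$ graphs. In particular $\mu_j((1-\eta)B)>\eta$. Let $H_j$ be the fields in \eqref{eqweak}. Testing with a fixed cutoff that equals $1$ on $(1-\eta)B$, we see that $H_j(0)$ is bounded. So along a subsequence $\mu_j|_B\to\nu$ weakly and $H_j\to H$ locally uniformly in $B$. The field $\RR\nu+H$ is the gradient of a function $u$ in $B$ with $\mu_u=\nu|_B$, and $u$ is stationary by \eqref{eqweak}.

Let $S$ be the closure of $(1-\eta)B$. By Lemma \ref{lemsing} there is a compact set $F\subset S\cap\Reg\cap\supp\nu$ with $\nu(S\setminus F)<\eta/2$. Near $F$, the support of $\nu$ is a smooth hypersurface. So there is $C_F\ge1$ such that, for all small $r$, $F$ is covered by at most $C_Fr^{-n}$ balls $B^i\Subset B$ of radius $r$ centered in $F$, and
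$$\limsup_j\beta^{L_i}_{\mu_j,1}(B^i)\le C_Fr,$$
where $L_i$ is the tangent plane at the center of $B^i$. Let $\delta$ be given by Theorem \ref{teo2} for the constants $CC_0$ and $\eta/(2C_F)$, and fix a small $r<\delta/C_F$. For large $j$ that theorem applies to $\mu_j$ in every $B^i$. The resulting graphs cover $\bigcup_iB^i$ up to $\mu_j$-measure $\eta/2$. Also $\mu_j(S\setminus\bigcup_iB^i)<\eta/2$ for large $j$. The number of graphs does not depend on $j$, and we have a contradiction.\qed

\section{The mass near $\partial B$ and the construction of $\Gamma$}\label{secbdry}

We now prove \eqref{eqmain}, with $B=B_1$. Take a Whitney covering of $B$ by balls $W=B(x_W,\ell_W)$, with $\ell_W=(1-|x_W|)/10$, such that the balls $4W$ have bounded overlap. Take a partition of unity $\psi_W\in C_c^\infty(2W)$ with $\psi_W\ge0$, $\psi_W\gtrsim1$ on $W$, and $|\nabla^k\psi_W|\lesssim\ell_W^{-k}$ for $k\le2$. Put
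$$m_W=\mu(4W),\qquad\theta_W=m_W/\ell_W^n,\qquad\text{so that }\sum_Wm_W\lesssim1.$$

\subsection{The low density balls}

\begin{lemma}\label{lembdry}
For each $\eta>0$ there is $\kappa>0$, depending only on $n$, $C_0$ and $\eta$, such that if $\ve$ is small enough, then
$\mu\bigl(B\setminus\bigcup_{\theta_W>\kappa}2W\bigr)\le\eta/2$.
\end{lemma}

The proof rests on the observation of Stein and Weiss \cite{SW} that a power $p<1$ of the modulus of a harmonic gradient is subharmonic.

\begin{proof}
Let $V=\RR(\mu|_B)+H$, with $H$ as in \eqref{eqweak}, and write $V=V_W+R_W$ with $R_W=\RR(\mu|_{4W})$. Then $V_W$ is a harmonic gradient in $4W$, and $|\nabla V_W|\lesssim1/\ell_W$ in $\frac72W$. Put $q=1/(2n)$. By Minkowski's inequality,
\begin{equation}\label{eqRW}
\int_{4W}|R_W|\,dx\lesssim\ell_Wm_W,\qquad\int_{4W}|R_W|^{1+q}\,dx\lesssim\theta_W^q\,\ell_Wm_W.
\end{equation}

\smallskip\noindent\emph{Step 1. An auxiliary function.}
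Fix $p$ with $\frac{n-1}n<p<1$. A symmetric matrix $M$ of order $n+1$ with zero trace satisfies $|M\xi|^2\le\frac n{n+1}|M|^2|\xi|^2$, where $|M|$ is the Hilbert--Schmidt norm. So for a harmonic gradient $Y$,
$$\Delta(1+|Y|^2)^{p/2}\ge p\Bigl(1-\frac{(2-p)n}{n+1}\Bigr)(1+|Y|^2)^{p/2-1}|\nabla Y|^2,$$
and the constant is positive. Let $e$ be a unit vector and let $\chi\in C_c^\infty(\R^{n+1})$ equal $1$ near $0$. For a large constant $C_1$, the function $F_1(\xi)=\chi(\xi)\,\xi\cdot e+C_1(1+|\xi|^2)^{p/2}$ then satisfies
\begin{equation}\label{eqSW}
\Delta\bigl(F_1(Y)\bigr)\gtrsim(1+|Y|)^{p-2}|\nabla Y|^2
\end{equation}
for every harmonic gradient $Y$. For $0<\tau\le1$ let $F_\tau(\xi)=\tau F_1(\xi/\tau)$. Then $F_\tau(Y)$ is subharmonic, and
\begin{equation}\label{eqF}
|\nabla F_\tau|\lesssim1,\qquad|\nabla F_\tau(\xi)-e|\lesssim(|\xi|/\tau)^q,\qquad|F_\tau(\xi)-F_\tau(\xi')|\lesssim\tau^{1-p}|\xi-\xi'|^p.
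\end{equation}
Let $\rho$ be either $1-|x|^2$ or $(1-|x|^2)(x\cdot e)_+^3$, and set
$$I_W=\int F_\tau(V)\,\Delta(\rho\psi_W)\,dx.$$
Note that $|\Delta(\rho\psi_W)|\lesssim1/\ell_W$. We have
\begin{equation}\label{eqI}
I_W\ge-C\mu(2W),\qquad|I_W|\lesssim\tau^{1-p}\ell_W^n,\qquad\Bigl|\sum_{\ell_W>s}I_W\Bigr|\lesssim\tau^{1-p}\quad\text{for small }s>0.
\end{equation}
For the first estimate, replace $V$ by $V-\RR(\mu|_{2W})$, which is a harmonic gradient in $2W$. This makes the integral nonnegative and changes it by $O(\mu(2W))$. For the second, subtract the constant $F_\tau(V_W(x_W))$ and use \eqref{eqRW} and \eqref{eqF}.

For the third, the Laplacian of $\rho\sum_{\ell_W>s}\psi_W$ has integral zero. It is $O(1/s)$ in a shell where $1-|x|\approx s$, and $O(1)$ elsewhere. In $B$ we have $V=\RR(\mu|_{2B})+a'+O(1)$ for a constant vector $a'$. The Riesz transform is bounded in $L^2$ of a sphere, and hence it maps finite measures in $\R^{n+1}$ boundedly into $L^{1,\infty}$ of the sphere \cite[Chapter 2]{T-book}. By Kolmogorov's inequality, $\int_{\partial B_r}|V-a'|^p\,d\HH^n\lesssim1$ for a.e.\ $r<1$. Subtracting $F_\tau(a')$ and using \eqref{eqF} proves the third estimate.

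Take $\tau=1$ and $\rho=1-|x|^2$ for a moment. Replacing $V$ by $V_W$ changes $I_W$ by $O(m_W)$. So \eqref{eqSW} and \eqref{eqI} give
\begin{equation}\label{eqLP}
\sum_W\ell_W\int_W(1+|V_W|)^{p-2}|\nabla V_W|^2\,dx\lesssim1.
\end{equation}

\smallskip\noindent\emph{Step 2. A lower bound for $I_W$.}
From now on $\rho=(1-|x|^2)(x\cdot e)_+^3$. Let $0<\kappa<\kappa'$, and call $W$ low if $\theta_W\le\kappa$. We denote by $o(1)$ quantities that tend to $0$ as $\kappa,\ve\to0$ with $\tau$ and $\kappa'$ fixed, uniformly in $\mu$. Put
$$M_W=\int e\cdot R_W\,\Delta(\rho\psi_W)\,dx=-c_n\int\partial_e(\rho\psi_W)\,d\mu,$$
so that $|M_W|\lesssim\mu(2W)$. We claim that
\begin{equation}\label{eqclaim}
\sum_{W\text{ low}}(M_W-I_W)_+\lesssim\tau^q+o(1).
\end{equation}
We distinguish three types of low balls.

Suppose that $|V_W|\le2\tau^2$ in $3W$. By \eqref{eqF},
$$|F_\tau(V)-F_\tau(V_W)-e\cdot R_W|\lesssim\tau^q|R_W|+\tau^{-q}|R_W|^{1+q}\quad\text{in }2W.$$
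Since $F_\tau(V_W)$ is subharmonic, \eqref{eqRW} gives $M_W-I_W\lesssim(\tau^q+(\kappa/\tau)^q)\,m_W$. These balls therefore satisfy \eqref{eqclaim}. For the other two types it is enough, by \eqref{eqI}, to show that $\sum\mu(2W)=o(1)$.

Suppose that $|V_W|\ge\tau^2$ in $3W$. Use \eqref{eqweak}, localized to $4W$, with the vector test function $\vphi V_W/|V_W|$, where $\vphi\in\Lip_c(3W)$ is a cutoff equal to $1$ on $2W$. Its Lipschitz constant is $O(\tau^{-2}\ell_W^{-1})$. So by \eqref{eqgrowth},
$$\tau^2\mu(2W)\le\int_{3W}|f|\,d\mu+C\tau^{-2}\kappa^{1/n}m_W.$$
The sum of the right sides is $O(\ve^{1/2}+\tau^{-2}\kappa^{1/n})=o(1)$.

In the remaining case $|V_W|$ takes a value below $\tau^2$ and a value above $2\tau^2$ in $3W$. Then $|V_W|\lesssim1$ in $\frac72W$. By normal families and unique continuation, $\int_W|\nabla V_W|^2\gtrsim_\tau\ell_W^{n-1}$. By \eqref{eqLP} these balls satisfy $\sum\ell_W^n\lesssim_\tau1$, so $\sum m_W\lesssim_\tau\kappa$. This proves \eqref{eqclaim}.

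\smallskip\noindent\emph{Step 3. Conclusion.}
Let $m=\sum_{\kappa<\theta_W\le\kappa'}m_W$. We apply the first estimate in \eqref{eqI} to the balls in this sum, and the second to those with $\theta_W>\kappa'$, which satisfy $\sum\ell_W^n\lesssim1/\kappa'$. Then the third estimate and \eqref{eqclaim} give, as $s\to0$,
$$\sum_{W\text{ low}}M_W\lesssim\tau^{1-p}(1+1/\kappa')+\tau^q+m+o(1).$$
With $\zeta=\sum_{W\text{ low}}\psi_W$, the left side equals
$$c_n\int\Bigl(2(x\cdot e)_+^4\,\zeta-3(1-|x|^2)(x\cdot e)_+^2\,\zeta-\rho\,\partial_e\zeta\Bigr)\,d\mu.$$
We have $\int(1-|x|^2)\,\zeta\,d\mu\lesssim\kappa\sum_W\ell_W^{n+1}\lesssim\kappa$. The function $\rho\,\partial_e\zeta$ is bounded, and it is supported in the sets $2W\cap2W'$ with $W$ low and $W'$ not low. So its integral is at most $C\kappa\sum_{\theta_{W'}>\kappa}\ell_{W'}^n\lesssim m+\kappa/\kappa'$ in modulus. Now sum over $e=\pm e_1,\dots,\pm e_{n+1}$. Since $\sum_ix_i^4+(1-|x|^2)\gtrsim1$ in $B$,
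\begin{equation}\label{eqlow}
\int\zeta\,d\mu\lesssim m+\tau^{1-p}(1+1/\kappa')+\tau^q+o(1).
\end{equation}

Fix a large integer $k$ and define $1=\kappa_0>\kappa_1>\dots>\kappa_k$ as follows. Given $\kappa'=\kappa_i$, choose first $\tau$ and then $\kappa=\kappa_{i+1}$ so that, for small $\ve$, the terms other than $m$ on the right of \eqref{eqlow} add up to at most $1/k$. These choices do not depend on $\mu$. For some $i<k$ the corresponding $m$ is $O(1/k)$. Then $\int\zeta\,d\mu\lesssim1/k$, and $\zeta=1$ in $B\setminus\bigcup_{\theta_W>\kappa_k}2W$. The lemma follows with $\kappa=\kappa_k$.
\end{proof}

\subsection{End of the proof of Theorem \ref{teo1}}
Let $\kappa$ be given by Lemma \ref{lembdry} and let $\mathcal W=\{W:\theta_W>\kappa\}$. By the growth condition and the bounded overlap,
\begin{equation}\label{eqpack}
\sum_{W\in\mathcal W,\ 4W\subset B(x,r)}\ell_W^n\lesssim\kappa^{-1}r^n\qquad\text{for all }x\text{ and }r.
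\end{equation}
Let $\eta'=c\,\kappa\eta\le1/2$, with $c$ a small constant. Let $\ve'$ and $J$ be the constants for which \eqref{eqint} holds with $CC_0$ and $\eta'$. The balls $W$ with $\int_{4W}|f|^2d\mu>\ve'\ell_W^n$ satisfy $\sum\mu(2W)\lesssim\sum\ell_W^n\lesssim\ve/\ve'$. For small $\ve$ their total mass is at most $\eta/4$, and we discard them.

For each remaining $W\in\mathcal W$ we apply \eqref{eqint} in $4W$. We obtain at most $J$ graphs that meet $2W$ and cover it up to measure $\eta'(4\ell_W)^n$. By \eqref{eqpack} these errors add up to at most $\eta/4$. Of each graph we keep the piece over the closed disc onto which $\overline{2W}$ projects. This piece lies in $5W$. Let $\Gamma$ be the union of $\partial B$ and all the pieces. Then $\Gamma$ is closed, and $\mu(B\setminus\Gamma)\le\eta$ by Lemma \ref{lembdry}.

It remains to check that $\Gamma$ is uniformly rectifiable. Let $x\in\Gamma$ and $0<r\le2$. The ball $B(x,r)$ meets $5W$ for only boundedly many $W$ with $\ell_W>r$. If it meets $5W$ and $\ell_W\le r$, then $4W\subset B(x,10r)$. So \eqref{eqpack} gives $\HH^n(\Gamma\cap B(x,r))\lesssim J\kappa^{-1}r^n$. If $x$ lies in a piece associated with $W$ and $r\le30\ell_W$, then this piece meets $B(x,r)$ in a set of measure $\gtrsim r^n$. Otherwise $\dist(x,\partial B)\le r/2$, and $B(x,r)$ contains a cap of $\partial B$ of radius comparable to $r$. In both cases $\Gamma\cap B(x,r)$ contains a subset of measure $\gtrsim r^n$ of a graph of slope at most $1$. This completes the proof.\qed

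\end{document}
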